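# Simple groups of type F in every dimension, and their measure equivalence classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every non-empty finite set $D$ of integers $\geq 2$ there is a simple group with a finite classifying space, of cohomological dimension $\max D$, whose $\ell^2$-Betti numbers are non-zero exactly in the degrees in $D$. In each dimension $\geq 3$ the simple groups with a finite classifying space fall into infinitely many measure equivalence classes.

## Introduction

A group is of *type $F$* if it has a finite classifying space, and of *type $F_\infty$* if it has one with finite skeleta. Simple groups of type $F_\infty$ and of infinite cohomological dimension are plentiful, beginning with Thompson's groups $T$ and $V$ (Brown [Br]). Simple groups of type $F$ are much harder to find. The first were constructed by Burger and Mozes [BM2] as lattices in products of two trees. They have dimension 2, and are all measure equivalent to the product $F_2\times F_2$ of two free groups.

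This leaves two problems. Is there a finitely presented simple group of each finite cohomological dimension $n\geq 2$? Are there infinitely many measure equivalence classes of simple groups of type $F$, or even of type $F_\infty$?

The closest earlier results known to me are the following. López Neumann [L] used $\ell^2$-Betti numbers to find infinitely many measure equivalence classes among the finitely presented simple Kac–Moody groups of Caprace and Rémy [CR]. These groups act properly on finite-dimensional contractible complexes and have finite subgroups of unbounded order, so they are not of type $F_\infty$ (Kropholler [K]). Fournier-Facio and Sun [FS] obtained finitely generated simple groups of every dimension $\geq 2$, by a limiting process which does not give finite presentations. Titz Mite and Witzel [TW] found simple lattices on 2-dimensional Euclidean buildings. Hughes [Hu] studied irreducible lattices in products with a Salvetti complex or a right-angled building as a factor. Amir and Lazarovich [AL] constructed simple uniform lattices in the product of a tree and a 2-dimensional Davis complex.

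Both problems are solved here, by a single construction. A finitely generated non-abelian free group $A$ is fixed in §2. For a finite simplicial graph $\mathcal G$ with vertex set $S$, the *graph product* $\Gamma(\mathcal G)$ is the free product of copies $A_s$ $(s\in S)$ of $A$, modulo the relations $[A_s,A_t]=1$ for adjacent $s,t$. Call $\mathcal G$ *irreducible* if it has at least two vertices and its complementary graph is connected.

**Simplicity Theorem 5.3.** *For every irreducible graph $\mathcal G$ there is a simple group $R(\mathcal G)$ of type $F$ which is measure equivalent and quasi-isometric to $F_2\times\Gamma(\mathcal G)$. Its cohomological dimension is one more than the largest size of a clique in $\mathcal G$.*

The $\ell^2$-Betti numbers of $R(\mathcal G)$ can be read off from $\mathcal G$, up to a common factor.

**Realization Theorem 6.2.** *For every non-empty finite set $D\subset\{2,3,\dots\}$ there is a simple group $R$ of type $F$ such that*
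$$\operatorname{cd}R=\max D,\qquad \{\,i \mid b^{(2)}_i(R)\neq 0\,\}=D .$$

**Measure Equivalence Theorem 6.3.** *For every $n\geq 3$ there are infinitely many measure equivalence classes of simple groups of type $F$ and cohomological dimension $n$.*

**Embedding Theorem 6.4.** *Every finitely generated right-angled Artin group of dimension $n\geq 1$ embeds in a simple group of type $F$ and dimension $n+1$.*

The overall strategy is that of Burger and Mozes: a normal subgroup theorem is applied to a lattice which is not residually finite. The new ingredients are the lattice itself and the Independence Theorem 4.3, which verifies the main hypothesis of the normal subgroup theorem in all dimensions at once.

The sections are arranged as follows. §1 contains two elementary facts about epimorphisms onto alternating groups. §2 states the results of Burger and Mozes and of Bader and Shalom which are needed. The lattice $\Lambda$ is constructed in §3. Its action on the cosets of a free subgroup is studied in §4, and the Simplicity Theorem is proved in §5. The other three theorems are deduced in §6.

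Here is how the argument runs when $\mathcal G$ consists of one edge and one isolated vertex, so that
$$\Gamma=(A_1\times A_2)*A_3 .$$
A Burger–Mozes group supplies a finite alphabet $B$ and rules $ab=b'a'$ for moving an element $a\in A$ past a letter $b\in B^{\pm}$. Form a larger alphabet $\Omega$ out of copies of $B$, each assigned to one of $A_1,A_2,A_3$. The group $A_s$ moves past its own letters by these rules, and commutes with all the other letters. The alphabets of $A_1$ and $A_2$ are disjoint, so the rules respect $[A_1,A_2]=1$. The result is a group
$$\Lambda=F\,\Gamma,\qquad F\cap\Gamma=1,$$
with $F$ free on $\Omega$. It is a cocompact lattice in the product of its closures in the permutation groups of $\Lambda/\Gamma$ and $\Lambda/F$.

The alphabet of $A_3$ overlaps the other two, and this has two effects. On the tree $\Lambda/\Gamma$ it makes the local action a full alternating group. On $\Lambda/F$, which is covered by three families of trees, it makes the local actions on nearby non-parallel trees independent. An induction extends this independence to all distances. It follows that both closures have only compact proper quotients, so that $\Lambda$ has only finite proper quotients. Since $\Lambda$ contains an infinite simple group, it has a smallest subgroup of finite index. This subgroup is simple, of type $F$ and of dimension 3.

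## 1. Independent epimorphisms

Let $Q=\operatorname{Alt}(d)$, with $d\geq 6$.

**Definition 1.1.** Homomorphisms $\phi_1,\dots,\phi_k$ with values in $Q$ are *independent on* a group $H$ if they are defined on $H$ and
$$(\phi_1,\dots,\phi_k):H\to Q^k$$
is onto.

**Proposition 1.2** (Hall [Ha]). *Epimorphisms $\phi_1,\dots,\phi_k:H\to Q$ are independent if and only if their kernels are distinct. In particular, pairwise independence implies independence.*

*Proof.* Necessity is clear. For sufficiency assume inductively that $\phi_1,\dots,\phi_{k-1}$ are independent, with common kernel $K$. The normal subgroup $\phi_k(K)$ is $1$ or $Q$. In the first case $\phi_k$ factors through $Q^{k-1}$. The maximal normal subgroups of $Q^{k-1}$ are the kernels of the projections, so $\ker\phi_k=\ker\phi_i$ for some $i<k$, contrary to hypothesis. ∎

**Proposition 1.3.** *Let $H$ act on the $d$-regular tree, and let $\phi_1,\dots,\phi_k$ be independent on $H$. They remain independent on the stabilizer in $H$ of any vertex $z$, in each of the following cases:*

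(i) *$H$ fixes two distinct vertices;*

(ii) *$H$ fixes a vertex, acts on the edges at that vertex by $\tau:H\to Q$, and $\phi_1,\dots,\phi_k,\tau$ are independent on $H$.*

*Proof.* (i) The group $H$ fixes an edge pointwise. Let $H'$ be the kernel of its action on a finite ball about this edge containing $z$. Filtering by the radius gives a normal series of $H/H'$ whose factors embed in products of copies of $\operatorname{Sym}(d-1)$. Thus every composition factor of $H/H'$ has order at most $(d-1)!<|Q|$. The quotient of $Q^k$ by the image of $H'$ is both a power of $Q$ and a quotient of $H/H'$, so it is trivial.

(ii) The $\phi_i$ are independent on $\ker\tau$, to which (i) applies. ∎

## 2. Lattices in products

A non-compact locally compact group is *just non-compact* if every non-trivial closed normal subgroup is cocompact. The *local action* of a group acting on a tree is the permutation group induced by a vertex stabilizer on the edges at that vertex.

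**Theorem 2.1** (Burger and Mozes [BM1, 3.2.1, 3.3.1]). *Let $G$ be a closed, non-discrete, vertex-transitive group of automorphisms of the $d$-regular tree, $d\geq6$, with local action $\operatorname{Alt}(d)$. Then $G$ is conjugate to the universal group $U(\operatorname{Alt}(d))$. In particular, each vertex stabilizer is transitive on every sphere about that vertex, and the index 2 subgroup $G^+$ preserving the bipartition is simple.*

Such a $G$ is just non-compact. Indeed, a normal subgroup not containing $G^+$ centralizes it, and so fixes the unique fixed vertex of each vertex stabilizer.

**Theorem 2.2** (Bader and Shalom [BS, Theorem 1.1]). *Let $G_1,G_2$ be second countable, compactly generated, totally disconnected, non-discrete locally compact groups, both just non-compact. If $\Lambda<G_1\times G_2$ is a cocompact lattice with dense projections, then every non-trivial normal subgroup of $\Lambda$ has finite index.*

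**Theorem 2.3** (Burger and Mozes [BM2, Theorem 6.4]). *For all sufficiently large even $d,d'$ there is a torsion-free group $\Pi$ acting on the product of the $d$-regular and $d'$-regular trees, preserving the factors and simply transitively on the vertices, such that the local actions are $\operatorname{Alt}(d)$ and $\operatorname{Alt}(d')$ and $\Pi$ has a simple subgroup of finite index.*

**Terminology 2.4.** Fix such a $\Pi$, with $d\geq6$ and $d'\geq12$. Let $Y$ be the $d$-regular factor, with base vertex $o$. The stabilizers of the base vertices of the two factors are free groups $E$ and $\widehat A$, and $\Pi=E\widehat A$ with $E\cap \widehat A=1$. The second factor is the Cayley tree of $E$ for a basis $B$ with $d'/2$ elements, and $\widehat A$ acts simply transitively on the vertices of $Y$.

Call a vertex of $Y$ *even* if its distance from $o$ is even. Let $A<\widehat A$ and $P=EA<\Pi$ be the index 2 subgroups preserving the even vertices. Thus $A$ is free of rank $r=d-1$, and is simply transitive on the even vertices. For $a\in A$ and $b\in B^\pm=B\cup B^{-1}$ there is a unique expression
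$$a\,b=a(b)\;a|_b\qquad\big(a(b)\in B^\pm,\ a|_b\in A\big).$$
The permutations $b\mapsto a(b)$ make up $\operatorname{Alt}(B^\pm)$, since this group has no subgroup of index 2. Write the local action at $o$ as
$$\tau:E\to Q=\operatorname{Alt}(d).$$

Since $\Pi$ is torsion-free and virtually simple, its non-trivial normal subgroups have finite index. So it acts faithfully on each tree, with infinite vertex stabilizers, and 2.1 applies. Hence $E$ is transitive on every sphere about $o$, and the closure $\overline P$ of $P$ in $\operatorname{Aut}(Y)$ is simple.

## 3. The group $\Lambda$

Fix an irreducible graph $\mathcal G$, and let $\Gamma=\Gamma(\mathcal G)$. The vertices $s\in S$ will be called *types*.

**Definition 3.1.** As $Q$ is not cyclic there are distinct $b_1,b_2\in B$ with $\tau(b_1),\tau(b_2)\neq1$. Choose four further elements $b_3,\dots,b_6\in B$. Choose a closed walk $s_0,s_1,\dots,s_N=s_0$ which uses every edge of the complement of $\mathcal G$, and extend it periodically.

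For $0\leq i\leq 2N+3$ take a copy $\beta_i$ of $B$, called a *block of type $s_i$*. The *alphabet* $\Omega$ is obtained from the disjoint union of the blocks by identifying the copies of $c_i$ in $\beta_{i-1}$ and $\beta_i$, for $1\le i\le 2N+3$, where

- $c_1,\dots,c_{N+1}$ are alternately $b_1$ and $b_2$;
- $c_{N+2},\dots,c_{2N+2}$ are alternately $b_3$ and $b_4$;
- $c_{2N+3}=b_5$.

Each letter of $\Omega^\pm$ has a *name* in $B^\pm$. A letter is *private* if it lies in only one block. Let $\Omega_s$ be the union of the blocks of type $s$, and let $F$ be the free group on $\Omega$. Define
$$\rho_s:F\to E$$
by sending each letter of $\Omega_s$ to its name, and every other letter to $1$.

**Proposition 3.2.** (i) *Distinct blocks of the same type are disjoint, and $\Omega_s\cap\Omega_t=\emptyset$ for adjacent $s,t$.*

(ii) *For distinct non-adjacent $s,t$, some block of type $t$ contains a letter $\omega$ with $\tau\rho_s(\omega)\neq1$.*

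(iii) *Every element of $B$ is the name of a private letter of each type. All the letters named $b_6$ are private.*

*Proof.* Consecutive $c_i$ are different, so only consecutive blocks meet, and their types are distinct and non-adjacent. This gives (i). For (ii) use one of the identifications $c_1,\dots,c_N$. For (iii), every type occurs among $\beta_1,\dots,\beta_N$, where only $b_1,b_2$ are shared, and also among $\beta_{N+2},\dots,\beta_{2N+1}$, where only $b_3,b_4$ are shared. ∎

**Definition 3.3.** Let $a\in A_s$ and $\omega\in\Omega^\pm$. If $\omega\in\beta^\pm$ for a block $\beta$ of type $s$, and $\omega$ has name $b$, let $a(\omega)\in\beta^\pm$ be the letter named $a(b)$, and let $a|_\omega=a|_b\in A_s$. Otherwise let $a(\omega)=\omega$ and $a|_\omega=a$. The group $\Lambda$ is the quotient of $F*\Gamma$ by the relations
$$a\,\omega=a(\omega)\;a|_\omega\qquad(s\in S,\ a\in A_s,\ \omega\in\Omega^\pm).$$

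**Proposition 3.4.** *Every element of $\Lambda$ is uniquely of the form $f\gamma$, with $f\in F$ and $\gamma\in\Gamma$.*

*Proof.* Existence is immediate from the relations. Associativity and inversion in $P$ show that the identities
$$(\gamma\delta)(\omega)=\gamma(\delta(\omega)),\qquad(\gamma\delta)|_\omega=\gamma|_{\delta(\omega)}\,\delta|_\omega,\tag{1}$$
$$\gamma|_\omega(\omega^{-1})=\gamma(\omega)^{-1},\qquad(\gamma|_\omega)|_{\omega^{-1}}=\gamma\tag{2}$$
hold for $\gamma,\delta$ in any one $A_s$.

By (1) each $A_s$ maps homomorphically to the wreath product $\Gamma\wr\operatorname{Sym}(\Omega^\pm)$. For adjacent $s,t$ the images commute. Indeed, let $a\in A_s$ and $a'\in A_t$. By 3.2 (i) and symmetry it suffices to consider $\omega\notin\Omega_t^\pm$, and then also $a(\omega)\notin\Omega_t^\pm$. Both products send $\omega$ to $a(\omega)$, with coordinates $a|_\omega\, a'=a'\,a|_\omega$.

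So $\gamma(\omega)$ and $\gamma|_\omega$ are defined for all $\gamma\in\Gamma$, and satisfy (1). By (1), the set of $\gamma$ satisfying (2) for all $\omega$ is closed under products, so it is all of $\Gamma$.

Now define right actions of $F$ and $\Gamma$ on the set $F\times\Gamma$ by
$$(f,\gamma)\cdot\omega=(f\,\gamma(\omega),\ \gamma|_\omega),\qquad(f,\gamma)\cdot\delta=(f,\gamma\delta).$$
The letters $\omega$ and $\omega^{-1}$ act inversely by (2), and the relations of $\Lambda$ hold by (1). Uniqueness follows from $(1,1)\cdot f\gamma=(f,\gamma)$. ∎

**Proposition 3.5.** (i) *The set $\Lambda_s=FA_s=A_sF$ is a subgroup, and $\rho_s$ extends to an epimorphism*
$$\rho_s:\Lambda_s\to P\ ;\ fa\mapsto\rho_s(f)\,a$$
*with $\rho_s^{-1}(E)=F$. It maps the subgroup generated by $A_s$ and one block of type $s$ isomorphically to $P$.*

(ii) *If $t$ is adjacent to $s$ and $af=f'a'$, with $a,a'\in A_t$ and $f,f'\in F$, then $\rho_s(f)=\rho_s(f')$.*

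*Proof.* (i) The formula is well defined by 3.4, and it respects right multiplication by $A_s$ and by letters. It is bijective on the normal forms in which $f$ is a word in the given block.

(ii) Moving $a$ past $f$ only replaces letters of $\Omega_t^\pm$ by letters of $\Omega_t^\pm$, and $\rho_s$ kills all of these. ∎

By 3.4 the set $\Lambda/\Gamma$ is identified with the vertex set of the Cayley tree $T$ of $F$. As $\Gamma$ permutes the cosets $\omega\Gamma$, the group $\Lambda$ acts on $T$ by automorphisms. The action is vertex-transitive, with stabilizer $\Gamma$.

**Proposition 3.6.** *The local action of $\Lambda$ on $T$ is $\operatorname{Alt}(\Omega^\pm)$.*

*Proof.* Let $H$ be the image of $\Gamma$ in $\operatorname{Sym}(\Omega^\pm)$. It consists of even permutations.

Let $s,t$ be the types of the last two blocks, with $\beta$ the one of type $s$. Take elements of $A_s$ and $A_t$ acting on $B^\pm$ as the 3-cycle $(b_5\ b_6\ b_6^{-1})$. Their supports in $\Omega^\pm$ meet only in the shared letter named $b_5$. Their commutator is therefore a 3-cycle, and two of its three points lie in $\beta^\pm$.

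Consider the $H$-invariant equivalence relation generated by lying in the support of a common 3-cycle of $H$. The group $H$ contains the alternating group of each class. Let $\Delta$ be the class containing the two points just found. Since $A_s$ is primitive on $\beta^\pm$, we have $\beta^\pm\subset\Delta$.

Suppose that $\beta_i^\pm\subset\Delta$, and that $\beta_j$ is a neighbouring block, of type $u$. Then $A_u$ fixes the letter named $b_6$ in $\beta_i$, so it preserves $\Delta$. It is transitive on $\beta_j^\pm$, which meets $\Delta$, so $\beta_j^\pm\subset\Delta$. Hence $\Delta=\Omega^\pm$. ∎

## 4. The action on $\Lambda/F$

**Terminology 4.1.** Let $X=\Lambda/F$, identified with $\Gamma$ by means of $\Lambda=\Gamma F$. Write $\Lambda(x,y,\dots)$ for the pointwise stabilizer of $x,y,\ldots\in X$, so that $\Lambda(x)=xFx^{-1}$.

The subgroup $\Lambda_s$ acts on $Y$ through $\rho_s$, and $F$ is the stabilizer of $o$. So $\Lambda$ acts on the forest $\Lambda\times_{\Lambda_s}Y$, whose set of even vertices is $X$. The component containing $x$ is the *$s$-tree at $x$*. Its even vertices form the coset $xA_s$. The action of $\Lambda(x)$ on the edges of this tree at $x$ is
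$$\tau_{x,s}:\Lambda(x)\to Q\ ;\ g\mapsto\tau\rho_s(x^{-1}gx).$$
Conjugation by $g\in\Lambda$ carries $\ker\tau_{x,s}$ to $\ker\tau_{gx,s}$.

An expression $h=a_1\cdots a_m\in\Gamma$, with *syllables* $a_i\in A_{t_i}$, is *reduced* if $m$ is minimal. This $m$ is the *length* of $h$. By Green's normal form theorem [Gr], two reduced expressions for $h$ differ by exchanges of consecutive syllables of adjacent types. In particular, a reduced expression is determined by $h$ and its sequence of types. Since $\Lambda$ preserves the cosets of each $A_s$ as a family, it follows that
$$\Lambda(x,y)\ \text{fixes every}\ xa_1\cdots a_i,\ \text{whenever}\ x^{-1}y=a_1\cdots a_m\ \text{is reduced}.\tag{3}$$

Let $\operatorname{Lk}(s)<\Gamma$ be generated by the $A_t$ with $t$ adjacent to $s$. It consists of the elements whose reduced expressions involve only these types.

**Definition 4.2.** An *exit* of a pair $x,y\in X$ is either

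- a pair $(x,s)$ such that no reduced expression for $x^{-1}y$ begins with a syllable of type $s$, or
- a pair $(y,u)$ such that no reduced expression for $x^{-1}y$ ends with a syllable of type $u$.

Exits $(v,s)$ and $(w,u)$ are *parallel* if $s=u$ and $v^{-1}w\in\operatorname{Lk}(s)$.

**Independence Theorem 4.3.** *For any family of pairwise non-parallel exits $(v,s)$ of $x,y$, the homomorphisms $\tau_{v,s}$ are independent on $\Lambda(x,y)$.*

*Proof.* Use induction on the length $m$ of $x^{-1}y$. For $m=0$ take $x=y=1$. By 3.2 (iii) the private letters of type $s$ generate a subgroup on which $\tau\rho_s$ is onto and all the other $\tau\rho_u$ are trivial. This proves the case $m=0$.

Let $m\geq1$. Choose a reduced expression $x^{-1}y=a_1\cdots a_m$, of types $t_1,\dots,t_m$, and write
$$x_i=xa_1\cdots a_i,\qquad y'=x_{m-1},\qquad t=t_m .$$

(a) *The exits at $y$ are independent.* They are also exits of $x_1,y$, and so is $(x_1,t_1)$. The latter is not parallel to any of them, say $(y,u)$, for otherwise $a_1$ would have type $u$ and could be moved to the end. By induction all these exits are independent on $\Lambda(x_1,y)$. Apply 1.3 (ii) to the $t_1$-tree at $x_1$ and its vertex $x$.

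By symmetry the exits at $x$ are independent too. In view of 1.2, it remains to show that $\tau_{x,s}$ and $\tau_{y,u}$ have different kernels on $\Lambda(x,y)$, for non-parallel exits $(x,s)$ and $(y,u)$. Note that $u\neq t$.

(b) *Suppose that $u$ is adjacent to $t$.* Then $(x,s)$, $(y',u)$ and $(y',t)$ are exits of $x,y'$; for the second, a final syllable of type $u$ in $x^{-1}y'$ could be moved past $a_m$.

These three exits are pairwise non-parallel. If the first two were parallel, so would be $(x,s)$ and $(y,u)$. If the first and third were parallel, $a_m$ would have type $s$ and could be moved to the beginning. The last two have different types.

By induction and 1.3 (ii), $\tau_{x,s}$ and $\tau_{y',u}$ are independent on $\Lambda(x,y',y)=\Lambda(x,y)$. On this group $\tau_{y',u}=\tau_{y,u}$, by 3.5 (ii).

(c) *Suppose that $u$ is not adjacent to $t$, and that $m=1$.* Take $x=1$ and $y=a\in A_t$. Here $s\neq t$. A private letter $p$ of type $s$ commutes with $A_t$, so $p\in\Lambda(1,a)$ and $\tau_{a,u}(p)=\tau\rho_u(p)$. If $s\neq u$, any such $p$ with $\tau\rho_s(p)\neq1$ distinguishes the kernels.

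So let $s=u$, write $\theta=\tau\rho_s:F\to Q$, and suppose that the kernels agree. Then $\tau_{1,s}$ and $\tau_{a,s}$ differ on $\Lambda(1,a)$ by an automorphism of $Q$. They agree on the letters $p$, whose images generate $Q$, so they are equal.

For $f\in F$ write $a^{-1}f=f'a'$, with $f'\in F$ and $a'\in A_t$. Then
$$a^{-1}(fpf^{-1})\,a=f'pf'^{-1}.$$
Thus $fpf^{-1}\in\Lambda(1,a)$, and $\theta(fpf^{-1})=\theta(f'pf'^{-1})$ for every $p$. Since $Q$ has trivial centre, $\theta(f)=\theta(f')$. In other words, the action of $a$ on $T$ preserves the function $\theta$ on vertices.

Label the oriented edge of $T$ from $f$ to $f\omega$ by $\theta(\omega)$. Let $H<\Lambda_t$ be the subgroup preserving the labels. It contains $F$ and $a$. Since $F$ is transitive on each sphere about $o$ in $Y$, the group $H$ contains every element of $A_t$ which moves $o$ by the same distance as $a$. Two vertices on that sphere are at distance 2, so $H$ contains one, and hence every, element of $A_t$ moving $o$ by distance 2. These elements generate $A_t$.

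It follows that $\theta$ is constant on each block of type $t$. This contradicts 3.2 (ii), since $\theta$ is trivial on the letter named $b_6$ in such a block.

(d) *Suppose that $u$ is not adjacent to $t$, and that $m\geq2$.* Assume that the kernels agree. As $(y',t)$ is an exit of $x,y'$, the homomorphism $\tau_{y',t}$ is onto on $\Lambda(x,y')$. So there is $g\in\Lambda(x,y')$ with
$$z=gy\neq y .$$
The points $y',y,z$ are distinct vertices of one $t$-tree. Conjugating by $g$ shows that $\tau_{x,s}$ and $\tau_{z,u}$ have the same kernel on $\Lambda(x,z)$. Hence $\tau_{y,u}$ and $\tau_{z,u}$ have the same kernel on $\Lambda(x,y,z)$.

We obtain a contradiction by showing, by descending induction on $i$, that $\tau_{y,u}$ and $\tau_{z,u}$ are independent on
$$H_i=\Lambda(x_i,y,z)\qquad(0\leq i\leq m-1).$$
They are independent on $\Lambda(y,z)$ by the case of length 1, and hence on $H_{m-1}$ by 1.3 (i).

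Suppose that they are independent on $H_i$, with $i\geq1$. The pairs $(x_i,t_i)$ and $(y,u)$ are exits of $x_i,y$. They are not parallel, because $t$ is not adjacent to $u$. By the induction on $m$, the homomorphisms $\tau_{x_i,t_i}$ and $\tau_{y,u}$ are independent on $\Lambda(x_i,y)$. By (3) this group fixes both $y'$ and $y$, so by 1.3 (i) they remain independent on $H_i$.

The element $g$ fixes $x_i$, again by (3). So $\tau_{x_i,t_i}$ and $\tau_{z,u}$ are independent on $\Lambda(x_i,z)$, and in the same way on $H_i$. By 1.2 the three homomorphisms
$$\tau_{y,u},\quad\tau_{z,u},\quad\tau_{x_i,t_i}$$
are independent on $H_i$. Apply 1.3 (ii) to the $t_i$-tree at $x_i$ and its vertex $x_{i-1}$. This shows that $\tau_{y,u}$ and $\tau_{z,u}$ are independent on $H_{i-1}$, as required. ∎

Only two cases of 4.3 will be used.

**Corollary 4.4.** (i) *For every $y\neq1$ in $X$ there are a type $t$ and an element $f\in F$ such that $fy\in yA_t$ and $fy\neq y$.*

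(ii) *For distinct non-adjacent $s,t$ and $1\neq a\in A_s$ there is $f\in\Lambda(1,a)$ with $\tau_{1,t}(f)=1$ and $\tau_{a,t}(f)\neq1$.*

*Proof.* (i) Write $y=y'a$, with $a\in A_t$ the last syllable of a reduced expression. Then $(y',t)$ is an exit of $1,y'$. So some $f\in\Lambda(1,y')$ moves the first edge of the path from $y'$ to $y$ in their $t$-tree.

(ii) The pairs $(1,t)$ and $(a,t)$ are non-parallel exits of $1,a$. ∎

## 5. The simple group $R(\mathcal G)$

Let $G_T$ and $G_X$ be the closures of the images of $\Lambda$ in $\operatorname{Aut}(T)$ and $\operatorname{Sym}(X)$, in the topology of pointwise convergence.

**Proposition 5.1.** *The groups $G_T$ and $G_X$ are second countable, compactly generated, totally disconnected, non-discrete, non-compact and locally compact. Both $\Lambda$ and $F\times\Gamma$ are cocompact lattices in $G_T\times G_X$.*

*Proof.* The tree $Y$ is locally finite, so each $A_s$ commensurates $F$, and hence so does $\Lambda$. The orbits of $F$ on $X$ are therefore finite. Thus the point stabilizers in $G_X$ are compact and open, as are the vertex stabilizers in $G_T$.

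These stabilizers are infinite. Indeed, $F$ acts on an $s$-tree as $E$ acts on $Y$, and $A_s$ acts faithfully on the subtree of $T$ spanned by the words in one block of type $s$. Both groups are transitive on countably infinite sets, and each is generated by a stabilizer together with the image of the finitely generated group $\Lambda$.

By 3.4 the group $\Lambda$ acts simply transitively on $\Lambda/\Gamma\times\Lambda/F$. So does $F\times\Gamma$, with $F$ acting on the first factor and $\Gamma$ on the second. Since $G_T\times G_X$ acts on this set with compact open stabilizers, both are cocompact lattices. ∎

**Proposition 5.2.** *The groups $G_T$ and $G_X$ are just non-compact.*

*Proof.* For $G_T$ apply 2.1 and 3.6.

The group $G_X$ preserves the family of cosets of $A_s$ and the tree distances within them. It therefore acts on the forest of $s$-trees, for each $s$. Let $N\neq1$ be a normal subgroup of $G_X$. Let $J$ be the set of types $s$ such that some element of $N$ preserves the coset $A_s\subset X$ and acts non-trivially on it.

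*If $s\in J$ then every coset of $A_s$ lies in one $N$-orbit.* The stabilizer of $A_s$ in $G_X$ is open, so $\Lambda_s$ is dense in it, and it acts on $Y$ through a subgroup of $\overline P$. The image of its intersection with $N$ is non-trivial and normalized by $P$. It is thus dense in the simple group $\overline P$, and so is transitive on the even vertices. The other cosets follow by conjugation.

*The set $J$ is not empty.* Since $G_X$ is transitive on $X$, some $n\in N$ has $y=n\cdot1\neq1$. Take $t$ and $f$ as in 4.4 (i). Then $n^{-1}fnf^{-1}\in N$ sends $1$ to $n^{-1}(fy)$, which lies in $A_t$ and is not $1$. So $t\in J$.

*If $s\in J$, and $t\ne s$ is not adjacent to $s$, then $t\in J$.* Choose $n\in N$ with $n\cdot1=a\in A_s$ and $a\neq1$, and take $f$ as in 4.4 (ii). Both $f$ and $n^{-1}fn$ fix $1$. The first acts trivially on the edges at $1$ of the $t$-tree at $1$, and the second does not. So $n^{-1}fnf^{-1}\in N$ preserves $A_t$ and acts non-trivially on it.

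As $\mathcal G$ is irreducible, $J=S$. Hence $N$ is transitive on $X$, and it is cocompact if it is closed. ∎

**Simplicity Theorem 5.3.** *The intersection $R=R(\mathcal G)$ of the finite index subgroups of $\Lambda$ is a simple group of type $F$, of finite index in $\Lambda$. It is measure equivalent and quasi-isometric to $F_2\times\Gamma$. If the largest clique in $\mathcal G$ has $c$ vertices, then $\operatorname{cd}R=c+1$.*

*Proof.* By 2.2, 5.1 and 5.2 every non-trivial normal subgroup of $\Lambda$ has finite index, and so contains $R$. In particular $\Lambda$ acts faithfully on $T$. By 3.5 (i) it contains a copy of $P$, and hence an infinite simple group. Such a group lies in $R$. So $R\neq1$, and $R$ has finite index.

The group $R$ preserves the bipartition of $T$. Its closure has finite index in the infinite simple group $G_T^+$, and so equals it. Consequently every non-trivial normal subgroup of $R$ is dense in $G_T^+$. Two such subgroups cannot commute, so their intersection is non-trivial.

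A non-trivial normal subgroup $N$ of $R$ has only finitely many conjugates in $\Lambda$. Their intersection is thus a non-trivial normal subgroup of $\Lambda$, and contains $R$. Hence $N=R$, and $R$ is simple.

The action of $R$ on $T$ is cocompact and without inversions. Its vertex and edge stabilizers are isomorphic to finite index subgroups of $\Gamma$. Now $\Gamma$ is a right-angled Artin group, whose Salvetti complex is a finite classifying space of dimension $c$. The associated graph of spaces is a finite classifying space for $R$, of dimension $c+1$.

For the lower bound take a clique $\sigma$ with $c$ vertices, a non-trivial element of each $A_s$ $(s\in\sigma)$, and a private letter of a type not in $\sigma$. These commute, and generate $\mathbb Z^{c+1}$ by 3.4. So $R$ also contains a copy of $\mathbb Z^{c+1}$, and $\operatorname{cd}R=c+1$.

Finally, cocompact lattices in the same compactly generated, second countable locally compact group are measure equivalent and quasi-isometric. This applies to $R$ and $F\times\Gamma$ by 5.1, and $F$ is isomorphic to a finite index subgroup of $F_2$. ∎

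## 6. The $\ell^2$-Betti numbers

Let $L$ be the flag complex of $\mathcal G$, and write $\widetilde b_j$ for the reduced rational Betti numbers, with $\widetilde b_{-1}(\emptyset)=1$. Write $|\sigma|$ for the number of vertices of a simplex $\sigma$. The empty simplex is allowed, and its link is $L$. Recall that $r$ is the rank of $A$.

**Proposition 6.1.** *There is a constant $\kappa>0$, depending on $\mathcal G$, such that for all $i$*
$$b_i^{(2)}(R(\mathcal G))=\kappa\sum_{\sigma\in L}(r-1)^{|\sigma|}\ \widetilde b_{\,i-2-|\sigma|}(\operatorname{lk}\sigma).$$

*Proof.* Measure equivalent groups have proportional $\ell^2$-Betti numbers (Gaboriau [Ga]). By 5.3 and the Künneth formula
$$b_i^{(2)}(R)=\kappa\, b_i^{(2)}(F_2\times\Gamma)=\kappa\, b_{i-1}^{(2)}(\Gamma).$$
The group $\Gamma$ is the right-angled Artin group of the flag complex $L'$ obtained from $L$ by replacing each vertex by $r$ pairwise non-adjacent copies. The theorem of Davis and Leary [DL] gives
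$$b_{i-1}^{(2)}(\Gamma)=\widetilde b_{i-2}(L').$$

The homology of $L'$ is known (Björner, Wachs and Welker [BWW]), and can be computed as follows. Its augmented rational chain complex is
$$\bigoplus_{\sigma\in L}\ \bigotimes_{s\in\sigma}\mathbb Q^r,$$
with differential the alternating sum of the augmentations $\mathbb Q^r\to\mathbb Q$. Split each $\mathbb Q^r$ as the sum of the kernel $\mathbb Q^{r-1}$ and a line. Group the resulting summands according to the set $\sigma$ of positions at which the kernel is taken. This expresses the complex as a direct sum, in which $\sigma$ contributes $(r-1)^{|\sigma|}$ copies of the augmented chain complex of $\operatorname{lk}\sigma$, shifted by $|\sigma|$. ∎

**Realization Theorem 6.2.** *For every non-empty finite set $D\subset\{2,3,\dots\}$ there is a simple group of type $F$ and cohomological dimension $\max D$, whose $\ell^2$-Betti numbers are non-zero exactly in the degrees in $D$.*

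*Proof.* For $D=\{2\}$ let $\mathcal G$ consist of two isolated vertices.

Otherwise let $n=\max D\geq3$. Form a compact PL manifold $M$ by adding to an $(n-2)$-ball one trivially attached handle of index $i-2$ for each $i\in D$ with $i<n$. A handle of index $0$ is a disjoint ball. Then $M$ is homotopy equivalent to the wedge of the corresponding spheres $S^{i-2}$.

Let $L$ be an iterated barycentric subdivision of a PL triangulation of $M$, fine enough that some two vertices are not joined by an edge path of length $\leq2$. Then $L$ is flag, and its 1-skeleton $\mathcal G$ is irreducible. The largest clique has $n-1$ vertices, so $\operatorname{cd}R(\mathcal G)=n$.

The link of a non-empty simplex $\sigma$ is a ball or a sphere of dimension $n-2-|\sigma|$. So in 6.1 it contributes only to degree $n$, and the top-dimensional simplices do contribute. The empty simplex contributes exactly to the degrees in $D\setminus\{n\}$. ∎

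**Measure Equivalence Theorem 6.3.** *For every $n\geq3$ there are infinitely many measure equivalence classes of simple groups of type $F$ and cohomological dimension $n$.*

*Proof.* For $j\geq1$ let $\mathcal G_j$ be the disjoint union of a clique on $n-1$ vertices and $j$ isolated vertices. It is irreducible, and $R_j=R(\mathcal G_j)$ has dimension $n$. By 6.1
$$\frac{b_2^{(2)}(R_j)}{b_n^{(2)}(R_j)}=\frac{j+(r-1)j}{(r-1)^{n-1}}=\frac{rj}{(r-1)^{n-1}} .$$
By [Ga] this ratio is a measure equivalence invariant. ∎

**Embedding Theorem 6.4.** *Every finitely generated right-angled Artin group of dimension $n\geq1$ embeds in a simple group of type $F$ and dimension $n+1$.*

*Proof.* Add an isolated vertex to the defining graph. The resulting graph $\mathcal G$ is irreducible, and its largest clique has $n$ vertices. As $R(\mathcal G)$ has finite index in $\Lambda$, it contains a non-trivial element $a_s$ of each $A_s$. By the normal form theorem for graph products, the $a_s$ of the original types generate a copy of the given group. ∎

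**Remark 6.5.** (i) By Haglund and Wise [HW] the fundamental group of a compact special cube complex embeds in a finitely generated right-angled Artin group. By 6.4 it therefore embeds in a simple group of type $F$.

(ii) Taking $D=\{3\}$ in 6.2 gives a simple group of type $F$ with negative Euler characteristic.

(iii) Every $R(\mathcal G)$ is measure equivalent to a product of two infinite groups, so its first $\ell^2$-Betti number vanishes. The construction does not address whether a finitely presented simple group can have $b_1^{(2)}>0$. Nor does it extend 6.3 to $n=2$, where it only produces groups measure equivalent to $F_2\times F_2$.
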